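\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step #1.~#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Confinement and Sharp Asymptotics for the Diffusion Dominated Keller--Segel Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the parabolic-elliptic Keller--Segel model with porous medium diffusion in dimensions two and three, in the whole diffusion dominated range $m>2-2/d$ and with no symmetry or smallness assumption. We prove that every bounded compactly supported density stays in a fixed ball for all times. It converges to the ground state at the rate $e^{-\lambda_1t}$, where $\lambda_1$ is the spectral gap of the linearized equation. We identify the leading term of the error and show that the rate is attained. The confinement comes from a maximum principle over hyperplanes, which is borderline in three dimensions and is closed there by a randomization argument.
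\end{abstract}

\section{Introduction}

In aggregation-diffusion models a population is spread by a local pressure and gathered by a nonlocal attraction. These models dissipate a free energy, and one expects its minimizer to attract all solutions. On the whole space the main obstacle is that the attraction fades with distance, so that part of the mass might drift away or come back arbitrarily slowly.

The basic example is the Keller--Segel model with degenerate diffusion,
\begin{equation}\label{KS}
\rho_t=\Delta\rho^m-\nabla\cdot(\rho\nabla u),\qquad u=\mathcal K*\rho\qquad\text{in }\R^d,\quad d\ge2,
\end{equation}
where $\mathcal K$ is the fundamental solution of $-\Delta$. Its free energy and dissipation are
\[
\mathsf G[\rho]=\frac1{m-1}\int\rho^m-\frac12\int\rho u,\qquad
\mathsf D[\rho]=\int\frac{|\nabla\rho^m-\rho\nabla u|^2}{\rho}.
\]
In the \emph{diffusion dominated} range $m>2-2/d$, which we always assume, solutions are global and bounded \cite{CC,LM}. For each mass there is a single stationary state $\rho_*$ up to translations. It minimizes $\mathsf G$ and is supported in a ball $\overline B_{R_*}$ \cite{LY,CCV,CHVY,CS}. Carrillo, Castorina and Volzone \cite{CCV} constructed it in the plane and proposed it as the limit of general solutions.

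Much less is known about the dynamics. Kim and Yao \cite{KY} proved exponential convergence for radial compactly supported data by comparing mass functions. Without symmetry, Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} proved convergence for $d=2$, with no rate. For $d\ge3$ the energy of a piece of mass stays bounded as it goes to infinity, and convergence itself is listed as open in \cite{CLLS,LM}. For other kernels, Shu obtained tightness in one dimension and for radial solutions in the plane \cite{Shu1,Shu2}. Deng \cite{Deng} recently obtained bounded supports and an exponential rate in one dimension, for $m>2$ and smooth kernels that grow at infinity.

This paper determines the long time behaviour for $d=2$, $m>1$ and for $d=3$, $m>4/3$. Let the initial datum be bounded and compactly supported, with centre of mass at the origin. We prove that \emph{the support of the solution is bounded uniformly in time}, and that
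\[
\|\rho(t)-\rho_*\|_1\le Ce^{-\lambda_1t},\qquad
\rho(t)=\rho_*+e^{-\lambda_1t}\big(\phi+o(1)\big)\quad\text{in }\dot H^{-1}.
\]
Here $\lambda_1>0$ is the first eigenvalue of the linearized equation once mass and centre of mass are fixed. The function $\phi$ lies in the corresponding eigenspace and is nonzero for suitable data. These results are Theorems \ref{support} and \ref{main}. Data with only a finite second moment keep uniformly bounded tails (Theorem \ref{tails}) and also converge. For $d\ge4$ we prove the same asymptotics only for data of nearly minimal energy; large data remain open there.

Our approach to confinement is to apply the maximum principle to $\int(x\cdot e-a)_+\rho$, as a function of the hyperplane $x\cdot e=a$. A hyperplane selected in this way avoids all heavy concentrations of mass, and Section 2 shows that the pressure on it is small. In three dimensions this pressure is still of the same order as the attraction across the hyperplane. Section 3 gains the missing small factor by colouring space at random and letting each colour select its own hyperplanes. It borrows the sliding paraboloids of the Aleksandrov--Bakelman--Pucci method (see \cite{Savin}) and the averaging over directions used in projection theorems. Section 4 passes from tails to supports. Section 5 finds the rate through entropy inequalities near equilibrium, in the spirit of \cite{BBDGV,BF}, and needs no regularity of the free boundary.

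\section{Half-space moments and the pressure on hyperplanes}

Put $q=1/(m-1)$. Let $\mathcal Y_M$ be the set of bounded nonnegative densities with mass $M$, finite second moment and zero centre of mass. We use three known results.

\begin{itemize}
\item[(A)] Each $\rho_0\in\mathcal Y_M$ generates a unique global solution $\rho(t)\in\mathcal Y_M$, with $\rho^m\in L^2_{loc}((0,\infty);H^1)$. It is bounded in terms of $d,m,M,\|\rho_0\|_\infty$, and $\mathsf G[\rho(t)]+\int_s^t\mathsf D[\rho]=\mathsf G[\rho(s)]$ for $s<t$. For uniformly bounded data, $\rho(t)$ depends continuously on $\rho_0$ in the Wasserstein distance \cite{CLM,LM}.
\item[(B)] Let $\varrho\ge0$ be a weak solution of $\varrho_t=\Delta\varrho^m-\nabla\cdot(\varrho\mathbf b)$ in $B_1\times(-1,0]$, with $\varrho,|\mathbf b|\le A$. Then $\varrho$ is H\"older continuous in $B_{1/2}\times(-1/4,0]$, with exponent and norm depending only on $d,m,A$ \cite{KZ,HZ}.
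\item[(C)] Among bounded densities with mass $M$, finite first moment and zero centre of mass, $\rho_*$ is the only minimizer of $\mathsf G$, and the only solution of $\nabla\rho^m=\rho\nabla u$ with $\rho^m\in H^1_{loc}$. It is radially decreasing and compactly supported, and $\frac m{m-1}\rho_*^{m-1}=(p_*)_+$ with $p_*=\mathcal K*\rho_*+\text{const}$ \cite{LY,CCV,CHVY,CS}.
\end{itemize}

Equation \eqref{KS} is invariant under
\begin{equation}\label{scal}
\rho\mapsto\nu^{-q}\rho(r_\nu x,\nu^{-q}t),\qquad r_\nu=\nu^{(1-q)/2},\quad\nu>0.
\end{equation}
This divides $\rho^{m-1}$ by $\nu$ and the mass by $\nu^qr_\nu^d$, a positive power of $\nu$. For $d=3$ that power is $\nu r_\nu$, so integrals of $\rho$ over planes are also divided by $\nu$.

Unless stated otherwise, $\rho_0\in\mathcal Y_M$ has compact support. Since $\nabla u$ is bounded, all moments are then locally bounded in time. By (B), $\rho$ is continuous and decays faster than any power, locally uniformly in $t>0$. This justifies the differentiations below. Constants $C,c$ may depend on $d,m,M,\|\rho_0\|_\infty$, except in Propositions \ref{pressure} and \ref{core}, where they depend only on $m$.

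Given a unit vector $e$, write $z=x\cdot e$ and $z'=y\cdot e$. Omitting $t$ and $e$ when possible, define
\begin{gather*}
U(t,e,a)=\int(z-a)_+\rho\,dx,\qquad \mu(a,w)=\int_{|z-a|\le w}\rho\,dx,\qquad P(a)=\int_{z=a}\rho^m,\\
F_w(a)=\frac1{|\mathbb S^{d-1}|}\iint_{z>a+w,\ z'<a-w}\frac{z-z'}{|x-y|^d}\,\rho(x)\rho(y)\,dx\,dy .
\end{gather*}
Primes on $U$ denote derivatives in $a$. Then $U''(a)=\int_{z=a}\rho$, and
\begin{equation}\label{evol}
\partial_tU=P-F_0,\qquad U(a+w)+U(a-w)-2U(a)=\int(w-|z-a|)_+\rho .
\end{equation}
Also $0\le U(a)-M(-a)_+\le U(0)$, because the centre of mass is zero. We call $a$ a \emph{$\nu$-contact point} if it maximizes $U-\frac\nu2(\cdot-b)^2$ for some $b$. By \eqref{evol}, at such a point
\begin{equation}\label{contact}
U''(a)\le\nu,\qquad\mu(a,w)\le4\nu w\quad\text{for all }w>0 .
\end{equation}
Maxima of this kind are locally Lipschitz in $t>0$. At almost every time, their derivative can be computed with the maximizer frozen.

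Apply (B) on cylinders of radius $r=\min\{1,\sqrt t\}$. If $\beta$ is the H\"older exponent, we get $U''(z)\ge c\,r^{d-1}\rho(x,t)^{1+(d-1)/\beta}$. Since $\rho$ is bounded, for every small $\gamma>0$
\begin{equation}\label{holder}
\rho^{m-1}(x,t)\le C(1+t^{-1/2})\,U''(z)^\gamma .
\end{equation}
In three dimensions we need a scale invariant version of this bound.

\begin{proposition}\label{pressure}
Let $d=3$. There are $C$ and $\gamma\in(0,1]$, depending only on $m$, with the following property. Suppose that $\nu\ge t^{1-m}$ and that, at time $t$,
\begin{equation}\label{thin}
\mu(a,w)\le\nu(w+r_\nu)\quad\text{for all }w>0 .
\end{equation}
Then at every point $x$ of the plane $\{z=a\}$,
\[
\rho^{m-1}(x,t)\le C\nu,\qquad
\rho^{m-1}(x,t)\le C\nu^{1-\gamma}\Big(\int_{\{z=a\}\cap B_{r_\nu}(x)}\rho\Big)^\gamma .
\]
\end{proposition}

\begin{proof}
Let $\Theta(t,e,a)$ be the least $\nu\ge t^{1-m}$ for which \eqref{thin} holds. Fix a finite time horizon. Let $K$ be the larger of $2$ and the supremum of $\rho^{m-1}(x,t)/\Theta(t,e,z)$ up to that time. This number is finite, and the quotient is invariant under \eqref{scal}. By the definition of $K$,
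\begin{equation}\label{apriori}
t\ge\tfrac12\ \text{ and }\ \mu(a,w)\le C(1+w)\ \text{ for all }w
\quad\Longrightarrow\quad\rho\le C'K^q\ \text{ on }\{|z-a|\le2\}.
\end{equation}

\step1{Forces at contact points.} Let $a_1,a_2$ be contact points with $\nu\le4$, at a time $t\ge1/2$. By \eqref{contact} and \eqref{apriori}, $P(a_2)\le CK$. Consider a point at distance $s$ from the plane $\{z=a_1\}$. The force exerted on it by the mass beyond that plane is at most $C/s$ by \eqref{contact}, and at most $CK^q$ by \eqref{apriori}. A pair counted in $F_0(a_1)$ but not in $F_0(a_2)$ has one point between the two planes. Integrating $\min\{K^q,1/s\}$ with the help of \eqref{contact} gives
\[
F_0(a_1)-F_0(a_2)\le C\log\big(K(2+|a_1|+|a_2|)\big).
\]

\step2{Condition \eqref{thin} propagates backwards in time.} Suppose that $\Theta(t_0,e,0)\le1$, so that $t_0\ge1$. Let $V(t,a)=U(t,a)-U(t_0,0)-U'(t_0,0)a$. Then $0\le V(t_0,a)\le a^2/2+|a|$. For $0\le\tau\le1/2$ put
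\[
X(\tau)=\max_a\big[V(t_0-\tau,a)-(1+\tau)a^2\big]-\max_a\big[V(t_0-\tau,a)-2a^2\big],
\]
and let $a_1,a_2$ be maximizers for the two terms. We have $X(0)\le1/2$ and $X\ge a_2^2/2$. By \eqref{evol} and Step 1,
\[
X'\le P(a_2)+F_0(a_1)-F_0(a_2)-a_1^2\le CK+X .
\]
Hence $X\le C$ for $\tau\le1/K$. At those times $|a_2|\le C$, and $V(a)\le V(a_2)+C+2a^2$ for all $a$. Taking second differences at $a_2$ yields $\mu(0,w)\le C(1+w)$. Therefore
\[
\rho\le CK^q,\qquad|\nabla u|\le CK^{2q/3}\qquad\text{for }|z|\le1,\quad t_0-1/K\le t\le t_0 .
\]
For the second bound, interpolate between $L^1$ and $L^\infty$ on the unit ball around the point, and use the bound on $\mu$ outside it.

\step3{Conclusion.} Let $x_0\cdot e=0$ and $\ell=\min\{1,K^{1-2q/3}\}$. By Step 2, the function $K^{-q}\rho(x_0+\ell y,t_0+\ell^2s/K)$ satisfies (B) with $A=A(m)$. If $K>2$, we can choose the point and the scaling so that $\Theta(t_0,e,0)=1$ and $\rho^{m-1}(x_0,t_0)\ge K/2$. H\"older continuity then gives
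\[
2\ge\mu(0,1)\ge cK^q\ell^3=c\min\{K^q,K^{3-q}\}.
\]
As $q<3$, this proves $K\le C$, which is the first assertion. For the second, scale to $\nu=1$. The same H\"older bound now holds on a ball of radius $c$, and we integrate it over the plane.
\end{proof}

\section{Confinement of the mass}

\begin{theorem}\label{tails}
Let $d\in\{2,3\}$ and $k\ge2$. Let $\rho_0\in\mathcal Y_M$, not necessarily compactly supported, satisfy $\int|x|^k\rho_0\le A$. Then
\[
\sup_{t\ge0}\int_{|x|>r}\rho(x,t)\,dx\le Cr^{-k}\qquad\text{for all }r>0,
\]
where $C$ depends only on $d,m,M,k,A$ and $\|\rho_0\|_\infty$.
\end{theorem}

Let us explain the difficulty. A unit mass spread over a distance $R$ has contact points with $\nu\approx1/R$, and the attraction across them is of order $R^{1-d}$. For $d=2$ this beats the pressure $\nu^{1+\gamma}$ allowed by \eqref{holder}. For $d=3$, Proposition \ref{pressure} gives a pressure $C\nu^2$, of exactly the same order as the attraction. We show that on average this constant can be made arbitrarily small. We need a standard property of contact sets.

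\begin{lemma}\label{abp}
Let $G$ be convex on $\R^j$ and $r_0>0$. Let $Z$ be the set of points $\xi$ that maximize $G-\frac12|\cdot-\eta|^2$ over $B_{r_0}(\xi)$ for some $\eta$. Then $\eta$ is a function of $\xi\in Z$, and this function does not increase Lebesgue measure.
\end{lemma}

\begin{proof}
On $Z$ the function $G$ is differentiable, $\nabla G$ is continuous, and $\eta=\xi-\nabla G(\xi)$. Let $\xi_1,\xi_2\in Z$ be close, and let $v=\nabla G(\xi_1)-\nabla G(\xi_2)$. Compare the tangent plane at $\xi_1$ with the paraboloid at $\xi_2$, at the point $\xi_2+v$. This gives
\[
G(\xi_1)-G(\xi_2)+\nabla G(\xi_1)\cdot(\xi_2-\xi_1)+\tfrac12|v|^2\le0 .
\]
Adding the symmetric inequality, we find $|v|^2\le v\cdot(\xi_1-\xi_2)$. Thus $|\eta_1-\eta_2|\le|\xi_1-\xi_2|$.
\end{proof}

We denote by $\langle\cdot\rangle_L$ the mean of a function of $(e,a)$ over $\mathbb S^{d-1}\times[-L,L]$. The next statement is written in the units in which $\nu=1$, so the mass is large.

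\begin{proposition}\label{core}
Let $d=3$. For every $\omega>0$ there is $H=H(\omega,m)$ such that the following holds. Assume that $H\le M\le L$, that $1\le t_1<t_2$, and that $U(t_1,e,0)\le2L^2$ for all $e$. Then, with $T=t_2-t_1+L^2$ and $C=C(m)$,
\[
\langle U(t_2)\rangle_L-\langle U(t_1)\rangle_L+\int_{t_1}^{t_2}\langle F_{3M}\rangle_L\,dt\le CM^2+\omega T .
\]
\end{proposition}

\begin{proof}
We use integers $N_1,n,N_2$ and scales $h_1=1$, $h_{i+1}\ge4h_i$. They are fixed at the end in terms of $\omega$ and $m$, and we take $H=3h_{N_2}$.

\step1{A randomized functional.} Choose uniformly and independently
\[
e\in\mathbb S^2,\qquad b\in[-L,L],\qquad\eps\in\{2^{-1},\dots,2^{-N_1}\},\qquad i\in\{1,\dots,N_2\}.
\]
Put $h=h_i$ and $\ell=h_{i+1}/4$. Then choose, again uniformly and independently, $\sigma_1,\dots,\sigma_n\in[0,h]$ and a colour $c\in\{1,\dots,n\}$ for each point of $\mathbb Z^3$. None of these choices depends on time.

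Fix a smooth $\chi\ge0$, supported in $(-1,1)^3$, whose integer translates add up to one. Set
\[
\chi_c(x)=\sum_{j\text{ of colour }c}\chi(x/\ell-j),\qquad g_c=\chi_c+\eps/n .
\]
Then $\sum_cg_c=1+\eps$, and at most eight of the $\chi_c$ are nonzero at any point. With respect to the colouring, $\chi_c(x)$ has mean $1/n$, and it is independent of $\chi_c(y)$ if $|x-y|>4\ell$. For $a\in\R$ and $s\in\R^n$ define
\[
\psi_c(z)=\tfrac12\sum_\pm(z-a\mp s_c)_+,\qquad J(t,a,s)=\sum_c\int g_c\psi_c\,\rho .
\]
The function $J$ is convex and Lipschitz in $(a,s)$. With $\Pi(r)=\frac{30}nr^2+30(|r|-h)_+^2$, let
\[
S(t)=\max_{a,s}\Big[J(t,a,s)-\tfrac12(a-b)^2-\sum_c\Pi(s_c-\sigma_c)\Big].
\]
From now on $(a,s)$ is a measurably chosen maximizer.

\step2{Position of the maximizer.} Clearly $|a-b|\le2M$. Let $s^*=\max_c|s_c|$. For $w\ge s^*$, the second difference in $a$ with increment $3w$ gives $\mu(a,w)\le9w$. The first order condition in $s_c$ reads
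\begin{equation}\label{first}
|\Pi'(s_c-\sigma_c)|=\tfrac12\int_{|z-a|<|s_c|}g_c\rho .
\end{equation}
It implies $60(s^*-2h)\le9s^*$. Therefore
\begin{equation}\label{adm}
s^*\le3h,\qquad|a|\le3L,\qquad\mu(a,w)\le9w\quad\text{for }w\ge3h .
\end{equation}
In particular, $0\le S-(1+\eps)U(b)\le CM^2$.

Let $\Sigma=\{|z-a|\le3h\}$. We say that $a$ is \emph{balanced} if $\int_\Sigma g_c\rho\le55h/n$ for every $c$. In that case \eqref{first} gives $|s_c-\sigma_c|<h/2$. The second difference in $s_c$ now yields
\begin{equation}\label{second}
\int(w-|z-a\mp s_c|)_+\,g_c\rho\le
\begin{cases}Cw^2&\text{always},\\ Cw^2/n&\text{if $a$ is balanced and }w\le h/2.\end{cases}
\end{equation}
Recall that $g_c\ge\eps/n$, and use \eqref{adm} for $w\ge h/4$. We see that the planes $\{z=a\pm s_c\}$ satisfy \eqref{thin} with $\nu=Cn/\eps$ always, and with $\nu=C/\eps$ if $a$ is balanced.

\step3{The time derivative.} Test \eqref{KS} with $\sum_cg_c\psi_c$. Outside $\Sigma$ every $\psi_c$ equals $(z-a)_+$, so the derivatives of the $g_c$ cancel there. By \eqref{adm} and Proposition \ref{pressure}, $\rho\le C(h)$ within distance one of $\Sigma$. Hence $\int_{B_r(x)}\rho\le C(h)\min\{r^3,r\}$ for $x\in\Sigma$. In particular $|\nabla u|\le C(h)$ on $\Sigma$, and all terms containing derivatives of the $g_c$ are at most $C(h)/\ell$.

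The remaining part of the drift is
\[
-\frac1{8\pi}\iint\big(\vartheta(x)-\vartheta(y)\big)\frac{z-z'}{|x-y|^3}\,\rho(x)\rho(y),\qquad\vartheta=\sum_cg_c\psi_c' .
\]
We write
\[
\vartheta(x)-\vartheta(y)=\sum_cg_c(y)\big(\psi_c'(z)-\psi_c'(z')\big)+\sum_c\big(g_c(x)-g_c(y)\big)\psi_c'(z).
\]
By convexity of $\psi_c$, the first sum contributes at most $-(1+\eps)F_{3h}(a)\le-(1+\eps)F_{3M}(b)$. The second sum vanishes unless $x\in\Sigma$, and is bounded by $C(|x-y|/\ell)^{1/2}$. It contributes at most $C(h)\ell^{-1/2}$. Consequently
\begin{equation}\label{Sprime}
S'\le\mathcal P-(1+\eps)F_{3M}(b)+C(h)\ell^{-1/2},\qquad
\mathcal P=\tfrac12\sum_{c,\pm}\int_{z=a\pm s_c}g_c\rho^m .
\end{equation}
By Step 2 and Proposition \ref{pressure}, we always have $\mathcal P\le Cn^2/\eps$.

\step4{The balanced case.} On the plane $\{z=a\pm s_c\}$ we now have $\rho^{m-1}\le C/\eps$, and the integral of $\chi_c\rho$ is at most $C/n$ by \eqref{second}. Let $x$ be a point of this plane with $\chi_c(x)\ge n^{-1/2}$. If $\ell\ge C(N_1)n^{1/2}$, then $\chi_c\ge\frac12n^{-1/2}$ on the disc appearing in Proposition \ref{pressure}. Thus $\rho^{m-1}(x)\le C\eps^{-1}n^{-\gamma/2}$. It follows that, on the whole plane,
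\[
g_c\rho^{m-1}\le\Gamma_c:=\frac\eps n\,\rho^{m-1}\mathbf 1_{\{\rho^{m-1}\le C/\eps\}}+C\eps^{-1}n^{-\gamma/2}\mathbf 1_{\{\chi_c>0\}} .
\]

Freeze all random choices except $(b,\sigma_c)$, and maximize first over the other components of $s$. What remains is a convex function of $(a,s_c)$ minus a penalty, which is quadratic for $|s_c-\sigma_c|\le h$. Apply Lemma \ref{abp} in the variables $(a,\sqrt{60/n}\,s_c)$. It shows that, on the balanced event, the law of $(a,s_c)$ has density at most $1/(2Lh)$. Since $s_c$ lies in an interval of length $2h$, the law of $a\pm s_c$ has density at most $1/L$. Finally, the sum over all dyadic $\eps$ of $\eps\rho^{m-1}\mathbf 1_{\{\rho^{m-1}\le C/\eps\}}$ is bounded by a constant. As $M\le L$, we obtain
\begin{equation}\label{bal}
\E\big[\mathcal P\,\mathbf 1_{\rm balanced}\big]\le\frac1L\,\E\int\rho\sum_c\Gamma_c\le\frac C{N_1}+C2^{N_1}n^{-\gamma/2}.
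\end{equation}

\step5{A bound on the potential.} Call $x$ \emph{light}, for given $t,e,h$, if $|z|\le4L$ and $\mu(z,w)\le36w$ for all $w\ge h$. By \eqref{adm}, all points of $\Sigma$ are light. Define
\[
\mathsf A_h[\varphi]=\frac1{LT}\int_{t_1}^{t_2}\E_e\int_{\rm light}\varphi\,\rho\,dx\,dt,\qquad
I_h(x)=\int_{\substack{|x-y|\le L\\|z-z'|\ge4h}}\frac{|z-z'|^2}{|x-y|^3}\,\rho(y)\,dy .
\]
Note that $\mathsf A_h[1]\le1$. We claim that $\mathsf A_h[I_h]\le C$.

For $|b'|\le6L$, let $\bar a(t,b')$ maximize $U-72(\cdot-b')^2$. This maximum lies between $U(b')$ and $U(b')+M^2$, so it decreases by at most $3L^2$ between $t_1$ and $t_2$. Also $P(\bar a)\le C$ by Proposition \ref{pressure}. Hence \eqref{evol} gives $\int_{t_1}^{t_2}F_0(\bar a)\,dt\le CT$.

Let $x$ be light, and write $b'=z-U'(z)/144+r$. The first order condition for $\bar a$ gives
\[
|\bar a-z-r|=\tfrac1{144}|U'(\bar a)-U'(z)|\le\tfrac14\max\{|\bar a-z|,h\}.
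\]
So $(\bar a-z)/r\in[\frac23,\frac43]$ whenever $|r|\ge h$. Suppose that $4h\le|z-z'|\le L$. Taking $r$ between $(z'-z)/4$ and $(z'-z)/2$, we see that $\bar a$ separates $z$ from $z'$ for a set of $b'$ of measure at least $|z-z'|/4$. Thus $\int F_0(\bar a)\,db'\ge c\int_{\rm light}I_h\rho$, and the claim follows.

\step6{The unbalanced case is rare.} By Lemma \ref{abp} with $j=1$, when only $b$ varies the law of $a$ has density at most $1/(2L)$. For a \emph{fixed} $a$ satisfying \eqref{adm}, the mean of $\int_\Sigma g_c\rho$ over colourings is at most $54h/n$. By Chebyshev's inequality, $a$ is unbalanced with probability at most
\[
\frac{n^3}{h^2}\iint_{x,y\in\Sigma,\ |x-y|\le4\ell}\rho(x)\rho(y).
\]
Integrating over $a$, we get
\begin{equation}\label{unb}
\frac1T\int_{t_1}^{t_2}\mathbb P(\text{unbalanced})\,dt\le\frac{3n^3}{N_2}\sum_{i=1}^{N_2}\mathsf A_{h_i}[\tau_i],\qquad
\tau_i(x)=\frac1{h_i}\int_{\substack{|z-z'|\le6h_i\\|x-y|\le h_{i+1}}}\rho(y)\,dy .
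\end{equation}
At light points, $\tau_i\le216$. Put $u_h(x)=\int\rho(y)/\max\{h,|x-y|\}\,dy$. Fix $\kappa\in(0,1)$ and let $\Lambda=300\kappa^{-3}$.

For a random direction $e$, the quantity $|z-z'|/|x-y|$ is uniform on $[0,1]$. Hence
\[
\E_e\tau_i(x)\le6\int_{|x-y|\le h_{i+1}}\frac{\rho(y)\,dy}{\max\{h_i,|x-y|\}} .
\]
The $h_i$ grow geometrically, so $\sum_{i\ge i_0}\E_e\tau_i\le Cu_{h_{i_0}}$ for every $i_0$. It follows that
\[
\sum_i\mathsf A_{h_i}\big[\tau_i\mathbf 1_{\{u_{h_i}\le\Lambda\}}\big]\le C\Lambda .
\]

Now let $u_h(x)>\Lambda$, and let $x$ be light for at least one direction. Distances below $4h/\kappa$ contribute at most $144/\kappa$ to $u_h(x)$, and distances above $L$ at most $1$. The intermediate distances therefore contribute at least $\Lambda/2$. By Markov's inequality, outside a set of directions of probability $2\kappa$, half of that contribution comes from points with $|z-z'|\ge\kappa|x-y|$. For such directions $I_h(x)\ge\kappa^2\Lambda/4\ge1/\kappa$. By Step 5,
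\[
\mathsf A_{h_i}\big[\tau_i\mathbf 1_{\{u_{h_i}>\Lambda\}}\big]\le216\big(2\kappa+\kappa\mathsf A_{h_i}[I_{h_i}]\big)\le C\kappa .
\]

Combining these two bounds with \eqref{unb}, \eqref{bal} and $\mathcal P\le Cn^2/\eps$, we find
\[
\frac1T\int_{t_1}^{t_2}\E\,\mathcal P\,dt\le\frac C{N_1}+C2^{N_1}n^{-\gamma/2}+C2^{N_1}n^5\Big(\kappa+\frac1{\kappa^3N_2}\Big).
\]
Choose $N_1,n,\kappa,N_2$, in this order, so that the right side is at most $\omega/2$. Then choose the $h_{i+1}$ recursively, so large that $\ell\ge C(N_1)n^{1/2}$ and $C(h)\ell^{-1/2}\le\omega/2$. It remains to integrate \eqref{Sprime} in time, use $0\le S-(1+\eps)U(b)\le CM^2$, divide by $1+\eps$, and take expectations.
\end{proof}

In the rest of this section we use \eqref{scal} to set $M=1$. Put $\alpha=1/2$ if $d=2$, and $\alpha=\min\{m-1,1/2\}$ if $d=3$. In both cases $d\alpha>d-2$.

\begin{corollary}\label{virial}
Let $d\in\{2,3\}$ and $\delta>0$. Let $R$ be large in terms of $\delta,m,\|\rho_0\|_\infty$. If $U(t,e,0)\le2R$ for all $e$ and all $t\in[t_1,t_2]$, then
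\[
\langle U(t_2)\rangle_R-\langle U(t_1)\rangle_R+\int_{t_1}^{t_2}\langle F_{\delta R}\rangle_R\,dt\le\delta R+\delta R^{1-d}(t_2-t_1).
\]
\end{corollary}

\begin{proof}
It is enough to take $\delta<1$ and prove the inequality with $F_{3\delta R}$ on the left and $C\delta$ on the right. Let $\nu=1/(\delta R)$. The maximum of $U-\frac\nu2(\cdot-b)^2$ lies between $U(b)$ and $U(b)+\delta R$. It is attained within distance $\delta R$ of $b$. By \eqref{evol}, the left side is thus at most $\delta R$ plus the time integral of the largest value of $P$ at $\nu$-contact points.

If $d=2$, then $P\le C(1+t^{-1/2})\nu^{1+\gamma}$ at these points by \eqref{holder}, and we are done.

Let $d=3$. For $t\le\nu^{-q}$, Proposition \ref{pressure} gives $P\le C\nu\min\{1,t^{1-m}\}\le C\nu t^{-\alpha}$. The integral over these times is $C\nu^{1-q(1-\alpha)}$, which is $o(R)$ since $q(1-\alpha)<2$. For $t\ge\nu^{-q}$ we rescale by \eqref{scal}. The mass becomes $(\nu r_\nu)^{-1}$, which tends to infinity with $R$, and $L=R/r_\nu$ is this mass divided by $\delta$. Apply Proposition \ref{core} with $\omega=\delta^3$. In the original variables, its right side is
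\[
C/\nu+\omega\nu R^2+\omega\nu^2(t_2-t_1)\le C\delta R+\delta R^{-2}(t_2-t_1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{tails}}

By (A) and approximation, we may assume that $\rho_0$ has compact support. For $a\ge R$ consider the barrier
\[
\overline U(t,a)=\eta R^ka^{1-k}\Big(2-\frac1{1+(t/a^d)^{1-\alpha}}\Big),
\]
where $\eta$ is small and $R$ is large in terms of $\eta$. It satisfies $|\overline U''|\le C\overline U/a^2$ and $\partial_t\overline U\ge0$. For $t\le a^d$ it also satisfies $\partial_t\overline U\ge c\,t^{-\alpha}a^{d\alpha-d}\,\overline U$.

Initially $U\le Aa^{1-k}<\overline U$. Suppose that equality first occurs at a time $t_0>0$, for some $e$ and some $a\ge R$. Such a point exists if the strict inequality ever fails, because higher moments are locally bounded. Up to time $t_0$ we have $U(t,e,0)\le2R$ for all $e$. Averaging $U\le\overline U$ over directions also gives
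\begin{equation}\label{tail}
\int_{|x|>r}|x|\rho\le C\eta R^kr^{1-k}\qquad\text{for }r\ge2R .
\end{equation}
Since \eqref{tail} implies the theorem, it suffices to reach a contradiction.

\step1{The contact does not occur in $[R,2R]$.} Let $Y=\langle U\rangle_R/R-1/4$. As the centre of mass is zero, $Y$ is comparable to $\int\min\{|x|^2/R^2,|x|/R\}\rho$. In particular, $U(a)\le C_1RY$ for $a\ge R$. Fix $Y_0>0$ with $2C_1Y_0<2^{1-k}\eta$.

There is $\delta\in(0,Y_0)$, independent of $R$, such that \eqref{tail} and $Y\ge Y_0$ imply $R^{d-1}\langle F_{\delta R}\rangle_R\ge\delta$. Otherwise, dilate to $R=1$ and take a weak limit of counterexamples as $\delta\to0$. By \eqref{tail}, the limit is a centred probability measure with $Y\ge Y_0$, so it is not a point mass. It therefore has $\langle F_w\rangle_1>0$ for small $w$, which contradicts lower semicontinuity.

For large $R$ we have $Y(0)\le Y_0$. Apply Corollary \ref{virial}, starting from the last time at which $Y\le Y_0$. It gives $Y(t_0)\le2Y_0$. Hence $U<\overline U$ on $[R,2R]$.

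\step2{The contact does not occur for $a>2R$.} At the contact point, $\partial_t\overline U\le P-F_0$ and $U''\le C\overline U/a^2\le C\eta/a$. Moreover $\mu(a,w)\le Cw/a$ for all $w$: take second differences if $w\le a/4$, and use the total mass otherwise.

If $d=3$, apply Proposition \ref{pressure} with $\nu=\max\{C/a,t_0^{1-m}\}$, together with the boundedness of $\rho$. If $d=2$, apply \eqref{holder}. In both cases
\[
P\le C\,\overline U\,\big(\eta^\gamma a^{-d}+t_0^{-\alpha}a^{-2}\big).
\]
By \eqref{tail}, at least half of the mass lies in $B_{2R}$. Also by \eqref{tail}, at least half of $U(a)=\overline U(a)$ comes from $B_{Ca}$. Hence $F_0\ge c\,\overline Ua^{-d}$, with $c$ independent of $\eta$. For small $\eta$ we conclude that
\[
\partial_t\overline U/\overline U+\tfrac c2a^{-d}\le Ct_0^{-\alpha}a^{-2}.
\]
Since $d\alpha>d-2$, this is impossible for large $R$. Indeed, the first term on the left exceeds the right side if $t_0\le a^d$, and the second one does if $t_0\ge a^d$. \qed

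\section{Confinement of the support and convergence to the ground state}

From now on $d\ge2$ is arbitrary, and we write $\mathsf E[\rho]=\mathsf G[\rho]-\mathsf G[\rho_*]$.

\begin{theorem}\label{support}
Let $\rho_0\in\mathcal Y_M$ satisfy $\rho_0\le A_0$ and $\supp\rho_0\subset B_{L_0}$. If $d\ge4$, assume also that $\mathsf E[\rho_0]$ is small enough in terms of $d,m,M,A_0,L_0$.
\begin{itemize}
\item[(i)] There is $L=L(d,m,M,A_0,L_0)$ such that $\supp\rho(t)\subset\overline B_L$ for all $t\ge0$.
\item[(ii)] For each $\eta>0$ there is $T$ such that $\rho=\rho(t)$ satisfies, for all $t\ge T$,
\begin{equation}\label{close}
\|\rho-\rho_*\|_\infty\le\eta,\qquad\supp\rho\subset\overline B_{R_*+\eta}.
\end{equation}
If $\mathsf E[\rho_0]$ is small enough in terms of $\eta,d,m,M,A_0,L_0$, then $T$ depends only on these quantities.
\end{itemize}
Moreover, if $d\in\{2,3\}$, then $\rho(t)\to\rho_*$ in $L^1\cap L^\infty$ for every $\rho_0\in\mathcal Y_M$, compactly supported or not.
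\end{theorem}

The proof uses a compactly supported barrier for $U$. Let $\gamma\le1$ be as in \eqref{holder}, and let $N=2+1/\gamma$.

\begin{lemma}\label{edge}
Let $0<a_0<L$. Put $v=\min\{1,ca_0L^{-d}\}$ and $A=cv^{1/\gamma}$, with $c$ small. On a time interval $[T,T']$, let $\ell(t)\in(a_0,L]$ be continuous and piecewise $C^1$, with $\ell'\ge v(t^{-1/2}-1)$. Assume that, for every $e$:
\begin{itemize}
\item[(a)] the set $\{|x|\le L,\ z\le a_0/2\}$ has mass at least $M/4$ for all $t\in[T,T']$;
\item[(b)] $U\le A(\ell(t)-a)_+^N$ for $t=T$, $a\ge a_0$, and also for $t\in[T,T']$, $a=a_0$.
\end{itemize}
Then $\supp\rho(t)\subset\overline B_{\ell(t)}$ for $t\in[T,T']$.
\end{lemma}

\begin{proof}
Compare $U$ with $A(\ell(t)-a)_+^N+\eps(t)$, where $\eps(t)=\eps_0e^{Kt}$. At a first contact we have $t>T$ and $a>a_0$. The mass beyond the hyperplane is then $\theta=-U'=AN(\ell-a)_+^{N-1}$. Since $(N-2)(1+\gamma)=N-1$, estimate \eqref{holder} gives
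\[
P\le C(1+t^{-1/2})A^\gamma\theta\le v(1+t^{-1/2})\theta .
\]
In every direction $U(L)\le\eps$, so the mass outside $B_{2L}$ is at most $C\eps/L$. By (a), $F_0\ge2v\theta-C'\eps$, with $C'$ independent of $\eps_0$ and $K$. Hence
\[
\ell'\theta+K\eps\le v(t^{-1/2}-1)\theta+C'\eps,
\]
which is false if $K>C'$. There is thus no contact, and we let $\eps_0\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{support}}

We first note a consequence of (C). Among uniformly bounded densities in $\mathcal Y_M$ supported in a fixed ball,
\begin{equation}\label{stab}
\mathsf E[\rho]\to0\quad\text{implies}\quad\|\rho-\rho_*\|_1\to0 .
\end{equation}
Indeed, weak limits are minimizers and the $L^m$ norms converge.

\step1{Bounded support.} Take $L\ge4(1+L_0+R_*)$. Use Lemma \ref{edge} with $T=0$, $a_0=L/2$ and
\[
\ell(t)=3L/4+v(2\sqrt t-t)_+ .
\]
Here $A\ge cL^{-(d-1)/\gamma}$. We need (a) and the inequality $U(t,e,L/2)\le A(L/4)^N$.

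For $d\le3$, both follow from Theorem \ref{tails}, once we choose $k$ and then $L$ large.

For $d\ge4$, both hold strictly at $t=0$ if $\mathsf E[\rho_0]$ is small. As long as they hold, the support stays in $\overline B_L$. Then \eqref{stab} and the decay of the energy show that they hold strictly. By continuity they hold for all times.

\step2{Convergence.} By (B) together with either Step 1 or Theorem \ref{tails}, the family $\{\rho(t)\}_{t\ge1}$ is precompact in $L^1\cap L^\infty$ and has uniformly integrable first moments. In particular, $\mathsf G$ is continuous on its closure. By (A) there are times $t_n\to\infty$ with $\mathsf D[\rho(t_n)]\to0$. Any limit of $\rho(t_n)$ solves $\nabla\rho^m=\rho\nabla u$, so it equals $\rho_*$ by (C). Thus $\mathsf E[\rho(t)]\to0$. Every limit point is then a minimizer, and so $\rho(t)\to\rho_*$.

\step3{Retraction of the support.} Let $\eta\le1$, and suppose that $\|\rho(t)-\rho_*\|_1\le\delta$ for $t\ge T_0\ge4$. Then $U(t,e,a)\le L\delta$ for $a\ge R_*$ and $t\ge T_0$. If $\delta$ is small in terms of $\eta$, Lemma \ref{edge} applies on $[T_0,\infty)$ with $a_0=R_*$, with $L+2$ in place of $L$, and with
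\[
\ell(t)=R_*+\eta+\big(L+1-R_*-\tfrac v2(t-T_0)\big)_+ .
\]
Together with (B), this gives \eqref{close} after a further time that depends only on the constants. If $\mathsf E[\rho_0]$ is small, \eqref{stab} allows us to take $T_0=4$. \qed

\section{Identification of the rate and of the asymptotic profile}

Let $\mathsf g(s)=(\frac{m-1}ms_+)^q$, so that $\rho_*=\mathsf g(p_*)$. The function $p_*$ is radial and $C^2$, with $p_*'<0$ for $r>0$. Put $B_*=B_{R_*}$, and let $\mathsf w=\mathsf g'(p_*)$ in $B_*$ and $\mathsf w=0$ outside. A small change $\zeta$ of the pressure changes the density by $\mathsf w\zeta$ and the potential by $\mathcal T\zeta=\mathcal K*(\mathsf w\zeta)$. This leads to the quadratic forms
\[
\mathsf Q(\zeta)=\int\mathsf w\,\zeta(\zeta-\mathcal T\zeta),\qquad
\mathsf D_*(\zeta)=\int\rho_*|\nabla(\zeta-\mathcal T\zeta)|^2 .
\]
Let $L^2_0(\mathsf w)$ be the orthogonal complement of the affine functions in $L^2(\mathsf w)$. Let $\mathcal V$ be the space of $\zeta\in H^1_{loc}(B_*)$ with $\int\mathsf w\zeta^2+\rho_*|\nabla\zeta|^2<\infty$, and put $\mathcal V_0=\mathcal V\cap L^2_0(\mathsf w)$. The spectral gap is
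\[
\lambda_1=\inf\big\{\mathsf D_*(\zeta)/\mathsf Q(\zeta):\ \zeta\in\mathcal V_0\setminus\{0\}\big\}.
\]
The positivity of $\mathsf Q$ in the next lemma is known; see \cite{CLLS}. We include the short argument.

\begin{lemma}\label{spectrum}
The form $\mathsf Q$ is coercive on $L^2_0(\mathsf w)$. There is a $\mathsf Q$-orthonormal basis $\zeta_j\in\mathcal V_0$ that diagonalizes $\mathsf D_*$, with eigenvalues $0<\lambda_1\le\lambda_2\le\dots\to\infty$. The functions $\theta_j=\zeta_j-\mathcal T\zeta_j$ satisfy
\begin{equation}\label{weak}
\int\rho_*\nabla\theta_j\cdot\nabla\varphi=\lambda_j\int\mathsf w\zeta_j\varphi\qquad\text{for all }\varphi\in\mathcal V .
\end{equation}
They extend to $C^{1,1}_{loc}(\R^d)$ solutions of
\begin{equation}\label{adjoint}
m\rho_*^{m-1}\Delta\theta_j+\nabla p_*\cdot\nabla\theta_j+\lambda_j\mathcal T\zeta_j=-\lambda_j\theta_j .
\end{equation}
\end{lemma}

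\begin{proof}
In terms of the distance $s$ to $\partial B_*$, we have $\rho_*\asymp s^q$ and $\mathsf w\asymp s^{q-1}$. By Hardy's inequality, $\mathcal V$ embeds compactly in $L^2(\mathsf w)$. In particular so does $H^1(B_*)$. By duality, $\mathcal T$ maps $L^2(\mathsf w)$ boundedly into $H^1_{loc}$, and it is compact and symmetric on $L^2(\mathsf w)$. Note also that $\mathcal T\partial_ip_*=\partial_ip_*$.

\step1{Coercivity.} Minimality of $\rho_*$ gives $\mathsf Q\ge0$ on $L^2_0(\mathsf w)$. Suppose that $\mathsf Q(\zeta)=0$. Then $\zeta-\mathcal T\zeta$ is affine. It is orthogonal to each $\partial_ip_*$, so it is constant. Thus $\zeta$ extends to a solution of $-\Delta\zeta=\mathsf w\zeta$ in $\R^d$ with a finite limit at infinity. We expand it in spherical harmonics.

The radial component is a multiple of $\partial_\nu[\nu p_*(x/r_\nu)]$ at $\nu=1$. This variation changes the mass, so the component vanishes. A component of degree $l\ge1$ has a radial profile that we write as $p_*'\xi$. Since $p_*'$ solves the equation of degree one, integration by parts gives
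\[
\int_0^\infty(p_*')^2\Big(\xi'^2+(l-1)(l+d-1)\frac{\xi^2}{r^2}\Big)r^{d-1}\,dr=0 .
\]
Hence $\zeta$ is a combination of the $\partial_ip_*$, and orthogonality to the coordinates forces $\zeta=0$. As $\mathcal T$ is compact, $\mathsf Q$ is coercive.

\step2{Eigenfunctions.} The spectral theorem now provides the basis, and each $\zeta_j$ can be taken to be a radial function times a spherical harmonic. If $\mathsf D_*(\zeta)=0$, then $\zeta-\mathcal T\zeta$ is constant and $\mathsf Q(\zeta)=0$. So $\lambda_1>0$. Identity \eqref{weak} holds for $\varphi\in(I-\mathcal T)\mathcal V_0$. It also holds for affine $\varphi$, since
\[
\int\rho_*\partial_i\theta_j=-\int\mathsf w\,\partial_ip_*\,\theta_j=0 .
\]
By coercivity, these two spaces span $\mathcal V$. Inside $B_*$, elliptic regularity and division by $\mathsf w$ give \eqref{adjoint}.

\step3{Regularity at the boundary.} Let $\xi(r)$ and $\tau(r)$ be the radial profiles of $\theta_j$ and $\mathcal T\zeta_j$, and let $l$ be their degree. Since $\mathsf w\zeta_j\in L^1$, the function $\tau$ is $C^1$ near $R_*$. By \eqref{weak}, $r^{d-1}\xi'(r)$ is the mean over $(r,R_*)$, with respect to $|\rho_*'|\,dr$, of
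\[
k=\frac{r^{d-1}}{|p_*'|}\Big(\lambda_j(\xi+\tau)-(m-1)\,l(l+d-2)\frac{p_*\xi}{r^2}\Big).
\]
The Cauchy--Schwarz inequality gives $\xi'=O(s^{-q/2})$. Moreover, $\xi=O(s^{-\beta})$ with $0\le\beta<q$ implies $\xi'=O(s^{-\beta})$. Iterating, $\xi$ is Lipschitz. Then $k$ is Lipschitz, and so is its mean. At $r=R_*$ we get $p_*'\xi'=-\lambda_j(\xi+\tau)$. Solving this equation for $r>R_*$ gives the extension.
\end{proof}

For $\rho\in\mathcal Y_M$, write $p=\frac m{m-1}\rho^{m-1}$, $f=\rho-\rho_*$ and $v=\mathcal K*f$. Define
\[
\mathsf h=\int_{p_*}^p\big(\mathsf g(p)-\mathsf g(s)\big)\,ds=\frac{\rho^m}{m-1}-\rho p_*+\rho_*^m\ge0,\qquad\mathsf H=\int\mathsf h .
\]
Then
\begin{equation}\label{EH}
0\le\mathsf E=\mathsf H-\tfrac12\|\nabla v\|_2^2 .
\end{equation}
We also need $\Phi=\int_{p_*}^p(s-p_*)\mathsf g(s)\,ds\ge0$. With $\kappa=p+|p_*|$, we have the pointwise bounds
\begin{equation}\label{point}
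\Phi+\rho(p-p_*)^2\le C\kappa\,\mathsf h,\qquad f^2\le C\kappa^{q-1}\mathsf h .
\end{equation}
By homogeneity it suffices to check them when $\kappa=1$. There $\mathsf h$ vanishes only at $p=p_*=1/2$ and at $(p,p_*)=(0,-1)$. Near these two points $\mathsf h$ is comparable to $(p-p_*)^2$ and to $\rho$, respectively, and the bounds follow. The weight $W=1+|p_*|^{q-1}$ is locally integrable and dominates $c\kappa^{q-1}$ on bounded sets. So $\|f\|_1^2\le C\mathsf H$ for bounded densities supported in a fixed ball.

\begin{proposition}\label{compact}
Let $\rho_n\in\mathcal Y_M$ satisfy \eqref{close} with $\eta=\eta_n\to0$. Assume that $\mathsf H[\rho_n]+\mathsf D[\rho_n]\le C\eps_n^2$ for some $\eps_n>0$. Then, along a subsequence, there is $\zeta\in\mathcal V_0$ such that $f_n/\eps_n\to\mathsf w\zeta$ in $L^1\cap\dot H^{-1}$, and
\[
\frac{\mathsf H[\rho_n]}{\eps_n^2}\to\frac12\int\mathsf w\zeta^2,\qquad
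\frac{\mathsf E[\rho_n]}{\eps_n^2}\to\frac12\mathsf Q(\zeta),\qquad
\liminf\frac{\mathsf D[\rho_n]}{\eps_n^2}\ge\mathsf D_*(\zeta).
\]
\end{proposition}

\begin{proof}
We drop the index $n$. Write $\nabla\rho^m-\rho\nabla p_*=\sqrt\rho\,\mathbf j$. By \eqref{EH},
\[
\|\mathbf j\|_2\le\mathsf D^{1/2}+C\|\nabla v\|_2\le C\eps .
\]

\step1{No entropy concentrates at the free boundary.} As a function of $(\rho^m,p_*)$, $\Phi$ is $C^1$. The chain rule gives the identity
\[
\nabla\Phi=(p-p_*)\sqrt\rho\,\mathbf j+\mathsf h\,\nabla p_* .
\]
For small $\delta$, let $\Gamma(s)$ equal $1$ for $s\le\delta^2$, equal $0$ for $s\ge\delta$, and be affine in $\log s$ in between. Test the identity with $\mathbf X=-\Gamma(p_*)\nabla p_*/|\nabla p_*|^2$ to get
\[
\int\Gamma(p_*)\,\mathsf h=\int\Phi\operatorname{div}\mathbf X+\int(p-p_*)\sqrt\rho\,\mathbf j\cdot\mathbf X .
\]
Where these integrands are nonzero, \eqref{close} gives $-o(1)\le p_*\le\delta$ and $\kappa\le2|p_*|+o(1)$. Hence $\kappa|\operatorname{div}\mathbf X|\le C/|\log\delta|+o(1)$ there. By \eqref{point},
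\[
\limsup_{n\to\infty}\ \eps^{-2}\int_{p_*\le\delta^2}\mathsf h\le C/|\log\delta| .
\]

\step2{Passage to the limit.} On compact subsets of $B_*$, the density $\rho$ is bounded below and $\mathsf h\asymp(p-p_*)^2$. So $(p-p_*)/\eps$ is bounded in $H^1_{loc}(B_*)$. A subsequence converges to some $\zeta$, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, and $\zeta\in\mathcal V$ by lower semicontinuity. By Taylor expansion, $\mathsf h/\eps^2\to\frac12\mathsf w\zeta^2$ in $L^1_{loc}(B_*)$ and $f/\eps\to\mathsf w\zeta$ in $L^2_{loc}(B_*)$.

Step 1 and \eqref{point} extend these limits to $L^1(\R^d)$ and to $L^2(B_{2R_*};W^{-1})$, respectively. The trace inequality on spheres embeds $H^1(B_{2R_*})$ in $L^2(W)$. Hence $f/\eps$ converges in $L^1\cap\dot H^{-1}$, and $\zeta\in\mathcal V_0$. The limit of $\mathsf E$ now follows from \eqref{EH}. The bound on $\mathsf D$ follows from lower semicontinuity on compact subsets of $B_*$.
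\end{proof}

Let $J$ be the multiplicity of $\lambda_1$, fix $\lambda'\in(\lambda_1,\lambda_{J+1})$, and put $\mathsf a_j=\int\theta_jf$.

\begin{corollary}\label{ineq}
There is $\eta>0$ such that every $\rho\in\mathcal Y_M$ satisfying \eqref{close} obeys
\[
\mathsf D\ge\tfrac32\lambda_1\mathsf E,\qquad\mathsf D+\lambda'\sum_{j\le J}\mathsf a_j^2\ge2\lambda'\mathsf E .
\]
\end{corollary}

\begin{proof}
Counterexamples with $\eta_n\to0$ would satisfy $\mathsf D\le C\mathsf E\le C\mathsf H$. Apply Proposition \ref{compact} with $\eps_n^2=\mathsf H[\rho_n]$. The limit $\zeta=\sum c_j\zeta_j$ is nonzero, and $\mathsf a_j/\eps_n\to c_j$. We would get either
\[
\sum\lambda_jc_j^2\le\tfrac34\lambda_1\sum c_j^2\qquad\text{or}\qquad\sum\lambda_jc_j^2\le\lambda'\sum_{j>J}c_j^2 .
\]
Both are impossible.
\end{proof}

We can now describe the long time behaviour completely.

\begin{theorem}[Sharp asymptotics]\label{main}
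Let $d=2$ and $m>1$, or $d=3$ and $m>4/3$. Let $\rho_0\in\mathcal Y_M$ be any compactly supported density. Then the support of $\rho(t)$ is bounded uniformly in time, and
\[
\|\rho(t)-\rho_*\|_1\le Ce^{-\lambda_1t},\qquad\mathsf G[\rho(t)]-\mathsf G[\rho_*]\le Ce^{-2\lambda_1t},
\]
with $C$ depending on $\rho_0$. There are real numbers $\alpha_1,\dots,\alpha_J$ such that
\[
e^{\lambda_1t}\big(\rho(t)-\rho_*\big)\longrightarrow\mathsf w\sum_{j\le J}\alpha_j\zeta_j\qquad\text{in }\dot H^{-1}(\R^d)\quad\text{as }t\to\infty .
\]
For some data arbitrarily close to $\rho_*$ the limit is nonzero, and then $\|\rho(t)-\rho_*\|_1\ge ce^{-\lambda_1t}$ for large $t$. The same conclusions hold for $d\ge4$ and $m>2-2/d$, under the smallness assumption of Theorem \ref{support}.
\end{theorem}

\begin{proof}
Take $\eta$ from Corollary \ref{ineq}, and $L,T$ from Theorem \ref{support}. The constants in Steps 1 and 2 depend on the datum only through $L$, $T$ and $\|\rho_0\|_\infty$.

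\step1{A first rate.} By (A) and Corollary \ref{ineq}, $\mathsf E(t)\le C\mathsf E(0)e^{-3\lambda_1t/2}$. The field $-\partial_t\nabla u$ is the $L^2$ projection of $\nabla\rho^m-\rho\nabla u$ onto gradients. Hence
\begin{equation}\label{length}
\|\nabla v(t)-\nabla v(s)\|_2\le C\int_s^t\mathsf D^{1/2}\le C\sqrt{(t-s)\mathsf E(s)}\qquad\text{for }s<t .
\end{equation}
Sum over unit time intervals, and use $\nabla v(t)\to0$ and \eqref{EH}. This gives
\begin{equation}\label{Hrate}
\mathsf H(t)^{1/2}\le C\sum_{n\ge0}\mathsf E(t+n)^{1/2}\le C\mathsf E(0)^{1/2}e^{-3\lambda_1t/4}.
\end{equation}

\step2{The modes.} Cut $\theta_j$ off outside a ball containing all the supports. Test \eqref{KS} with it and subtract the stationary equation. By \eqref{weak},
\[
\int\rho_*\nabla v\cdot\nabla\theta_j=\lambda_j\int f\,\mathcal T\zeta_j .
\]
So, by \eqref{adjoint}, the terms linear in $f$ add up to $-\lambda_j\mathsf a_j$. We are left with
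\[
\mathsf a_j'+\lambda_j\mathsf a_j=\int\big(\rho^m-\rho_*^m-m\rho_*^{m-1}f\big)\Delta\theta_j+\int D^2\theta_j:\Big(\nabla v\otimes\nabla v-\tfrac12|\nabla v|^2I\Big).
\]
The first bracket lies between $0$ and $(m-1)\mathsf h$. By \eqref{EH}, the right side is therefore at most $C_j\mathsf H$ in absolute value. By \eqref{Hrate}, $e^{\lambda_1t}\mathsf a_j(t)$ has a limit $\alpha_j$. This limit vanishes for $j>J$, while
\begin{equation}\label{alpha}
|\alpha_j-\mathsf a_j(0)|\le C\mathsf E(0)\qquad\text{for }j\le J .
\end{equation}

\step3{The sharp rate and the profile.} The second inequality of Corollary \ref{ineq} now gives $\mathsf E'\le-2\lambda'\mathsf E+Ce^{-2\lambda_1t}$ for $t\ge T$. Hence $\mathsf E\le Ce^{-2\lambda_1t}$. The first inequality in \eqref{Hrate} gives the same bound for $\mathsf H$, and so for $\|f\|_1^2$.

Let $t_n\to\infty$ and $\delta\in(0,1)$. By (A), there are times $s_n\in[t_n-\delta,t_n]$ with $\mathsf D(s_n)\le C\delta^{-1}e^{-2\lambda_1s_n}$. Apply Proposition \ref{compact} to $\rho(s_n)$ with $\eps_n=e^{-\lambda_1s_n}$. By Step 2, every limit $\zeta$ has coefficients $\alpha_j$. By \eqref{length}, the functions $e^{\lambda_1t_n}f(t_n)$ and $e^{\lambda_1s_n}f(s_n)$ differ by at most $C\sqrt\delta$ in $\dot H^{-1}$. Letting $\delta\to0$ proves the convergence to the profile.

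\step4{The rate is attained.} By density, there is $\zeta\in C_c^\infty(B_*)\cap\mathcal V_0$ with $\int\mathsf w\zeta\theta_1\ne0$. Take $\rho_0=\rho_*+\eps\mathsf w\zeta$ with $\eps$ small. Then $\mathsf E(0)=O(\eps^2)$, while $\mathsf a_1(0)$ is a nonzero multiple of $\eps$. By Theorem \ref{support}, $L$ and $T$ can be taken independent of $\eps$. So \eqref{alpha} gives $\alpha_1\ne0$ for small $\eps$. The lower bound follows from $|\mathsf a_1|\le C\|f\|_1$.
\end{proof}

\end{document}
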